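\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\sD}{\mathsf D}
\newcommand{\sM}{\mathsf M}
\newcommand{\OG}{O_{\mathcal G}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jap}[1]{\langle#1\rangle}
\DeclareMathOperator{\dist}{dist}
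\DeclareMathOperator{\Div}{div}

\begin{document}
\title{Nonlinear inviscid damping in three dimensions\\ with prescribed asymptotic profile}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct smooth solutions of the incompressible Euler equations on $\T^3$ which exist for all positive times, have no continuous symmetry, and converge to a shear flow by inviscid damping. The limit can be any sufficiently regular non-constant shear flow whose linearized evolution grows at most polynomially; the Kolmogorov flow is an example. The asymptotic profile is prescribed. It is a Gevrey function of all three variables, supported away from the critical points of the shear, and it need not be small. The velocity converges like $t^{-1}$ and its component across the shear decays like $t^{-2}$. The vorticity remains bounded, and converges weakly but not strongly. The same result holds for the Couette flow on $\T\times\R\times\T$.
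\end{abstract}

\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}
This paper concerns the three-dimensional incompressible Euler equations
\begin{equation}\label{euler}
\partial_tu+u\cdot\nabla u+\nabla p=0,\qquad \Div u=0,
\end{equation}
near a plane shear flow $U(y)e_1$. Here $u=(u^1,u^2,u^3)$ and, unless stated otherwise, $(x,y,z)\in\T^3$ with $\T=\R/2\pi\Z$. In two dimensions a shear mixes the vorticity of a disturbance, and the velocity of the disturbance then decays although there is no dissipation. This is called inviscid damping. We ask whether it occurs in three dimensions for solutions which cannot be reduced to two dimensions by a symmetry. We prove that it does, and that the leading term of the disturbance can be prescribed.

\subsection{Background}
Let $\cT_t$ be the flow of the shear, and write
\[
\cT_t(x,y,z)=(x+tU(y),y,z),\qquad f^\sharp(t)=f(t)\circ\cT_t .
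\]
For the Couette flow $U(y)=y$ the linearized problem is explicit. If $w$ is the disturbance, $\Omega=\partial_zw^1-\partial_xw^3$, and hats denote the Fourier transforms of $w^\sharp$ and $\Omega^\sharp$ at the frequency $(k,\eta,l)$, then
\begin{equation}\label{kelvin}
\widehat{w^2}(t)=\frac{k^2+\eta^2+l^2}{k^2+(\eta-kt)^2+l^2}\,\widehat{w^2}(0),\qquad
\partial_t\widehat\Omega=-il\,\widehat{w^2}.
\end{equation}
For $k\ne0$ the first formula gives Orr's decay rate $t^{-2}$ \cite{Orr}. The second has no analogue in two dimensions. For $k=0$ it gives linear growth, the lift-up effect \cite{EP}. For $k\neq0$ it shows that $\widehat\Omega$ has a limit, and the velocity decays only if this limit is zero. The decaying solutions thus form a subspace of infinite dimension and infinite codimension, parametrized by one scalar function. Their gradients do not decay, so the nonlinear problem is not a short-range perturbation of the linear one.

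\subsubsection{Existing work on inviscid damping}
In two dimensions, Bedrossian and Masmoudi \cite{BM} proved nonlinear inviscid damping for small Gevrey perturbations of the Couette flow. Ionescu and Jia \cite{IJ} and Masmoudi and Zhao \cite{MZ} treated monotone shear flows in a channel. See \cite{HIZ} for vorticity supported up to the walls and \cite{GL} for the infinite channel. The linear theory for shear flows with critical points is developed in \cite{WZZ,BCJ} and the references therein. Some regularity is necessary \cite{LZ}. The Gevrey condition is due to echoes: a mode passing through its critical time $t=\eta/k$ excites modes with other critical times, and a chain of such events amplifies high frequencies faster than any power of the frequency \cite{MV,BM,DM}.

For the Vlasov--Poisson equations, damped solutions were first constructed from their behavior at $t=+\infty$ by Caglioti and Maffei \cite{CM}; see also \cite{HV,IPWW}. We take the same point of view.

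\subsubsection{Global solutions in three dimensions}
The stability theorems for the three-dimensional Couette flow \cite{BGM,WZ} require viscosity, and the size of the admissible perturbations vanishes with it. For \eqref{euler} itself, there are global solutions which are invariant under a one-parameter group of translations. These consist of a planar flow and a passive scalar; the flows $(U(y),0,G(x-tU(y)))$ of \cite{DiM,BT} are examples.

Few non-stationary global smooth solutions are known without symmetry. On $\T^3$, quasi-periodic and almost periodic solutions were obtained in \cite{EPT,FM} by gluing compactly supported steady flows \cite{Gav}. Explicit solutions on some other manifolds are given in \cite{HP}. On $\R^3$, localized perturbations of rigid rotation are global because inertial waves disperse \cite{GPW,RT}. To our knowledge, it was not known whether any solution of \eqref{euler} without continuous symmetry converges to a shear flow by mixing, even in the Couette case.

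\subsection{Main results}
Fix an integer $K\ge1$. All functions below are $2\pi/K$-periodic in $x$. For $(k,l)\in K\Z\times\Z$ let $\kappa=(k^2+l^2)^{1/2}$. We say that $U$ is \emph{stable of order $M\ge0$} if the solutions of Rayleigh's equation
\begin{equation}\label{rayleigh}
(\partial_t+ikU)(\partial_y^2-\kappa^2)\phi-ikU''\phi=0
\end{equation}
satisfy, uniformly in $k\in K\Z\setminus\{0\}$, $l\in\Z$ and $t\in\R$,
\begin{equation}\label{stable}
\norm{\phi(t)}_{L^2(\T)}\le C\jap t^M\norm{\phi(0)}_{L^2(\T)} .
\end{equation}
By Lemma \ref{lem:arnold}, this holds with $M=3$ if $U''=-q(y)(U-c)$ for a constant $c$ and a function $q\geq 0$ with $\sup q<K^2$. In particular it holds for the Kolmogorov flow $U=\sin y$ with $K=2$.

For $0<s<1$, let $\cG^s$ be the Gevrey class of functions with $|\partial^\alpha f|\le C^{|\alpha|+1}|\alpha|!^{1/s}$ for all $\alpha$.

\begin{theorem}[Inviscid damping on $\T^3$]\label{thm:main}
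For each $M\geq0$ there is $s\in(0,1)$ with the following property. Let $U\in\cG^s(\T)$ be stable of order $M$, and let $I$ be a closed interval on which $U'$ does not vanish. Let $F\in\cG^s(\T^3)$ be real valued and supported in $\{y\in I\}$, with
\begin{equation}\label{Fhyp}
\int_\T F\,dx=0,\qquad \partial_xF<1 .
\end{equation}
Then there are $T>0$ and a smooth solution $u$ of \eqref{euler} on $[T,\infty)\times\T^3$ such that, in $H^r$ for every $r$,
\begin{equation}\label{asym}
(u^1)^\sharp=U+\frac Ft+O(t^{-2}),\qquad
(u^2)^\sharp=\frac F{U't^2}+O(t^{-3}),\qquad
(u^3)^\sharp=O(t^{-3}).
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
If $F\not\equiv0$, this solution has the following properties.
\begin{itemize}
\item[(i)] For each integer $r\ge0$ and large $t$, $\norm{u(t)-Ue_1}_{H^r}\approx t^{r-1}$.
\item[(ii)] The vorticity $\omega=\nabla\times u$ is bounded, and $\omega^\sharp=-U'(1-\partial_xF)e_3+O(t^{-1})$. As $t\to\infty$, $\omega(t)$ tends weakly to $-U'e_3$ and has no strong limit point in $L^2$.
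\item[(iii)] If $\partial_xF$ and $\partial_zF$ are linearly independent, then $u(t)$ is not invariant under any one-parameter group of translations.
\end{itemize}
\end{corollary}

\begin{remark}
Theorem \ref{thm:main} is an existence theorem. One cannot expect \eqref{asym} for an open set of data, in view of \eqref{kelvin}. The theorem has one free scalar function, as does the space of decaying linear solutions. We do not address uniqueness.
\end{remark}

\begin{remark}
The inequality in \eqref{Fhyp} is one-sided. It says that the limiting vorticity profile does not vanish on $\{y\in I\}$, and it allows $\partial_xF$ to be arbitrarily large and negative. The exponent $s$ given by the proof is close to $1$ and is surely not optimal. What matters is that $s<1$, so that $F$ can vanish near the critical points of $U$.
\end{remark}

\begin{remark}
The field $(u^1,-u^2,-u^3)(-t,-x,y,z)$ also solves \eqref{euler}. Hence there are three-dimensional solutions which leave $Ue_1$ at $t=-\infty$ in the energy norm.
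\end{remark}

The proof is outlined in \S\ref{sec:outline}. We first solve the Lagrangian equations to all orders in $1/t$, with an error $e^{-ct^s}$. This is not enough for an energy estimate, since the linearization about the approximate solution has coefficients of size one. The main step is to reduce the error below every exponential. As in \cite{MV,BM}, we control echoes by a Gevrey weight which moves with the shear. Such a weight is not propagated near the critical points of $U$, and the pressure carries the disturbance there at once. We therefore use a second weight, which is propagated everywhere, and a spatial weight which governs the exchange between the two.

The Couette flow has no critical points, and a part of the same proof gives the following result; see \S\ref{sec:couette}.

\begin{theorem}\label{thm:couette}
There is $s\in(0,1)$ such that the conclusion of Theorem \ref{thm:main} holds on $\T\times\R\times\T$ for $U(y)=y$, $K=1$, and every compactly supported $F\in\cG^s$ satisfying \eqref{Fhyp}.
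\end{theorem}

\subsubsection*{Notation and conventions}
We write $\jap t=(1+t^2)^{1/2}$. The average of $f$ in $x$ is $\bar f$, and $f_{\ne}=f-\bar f$. A function is \emph{supported in} an interval if it vanishes for $y$ outside that interval. The Leray projection is $\PP=1-\nabla\Delta^{-1}\Div$; it fixes constant fields. The symbols $\nabla$, $\Delta$, $\Div$ and $U'$ always refer to the variables $(x,y,z)$. We write $f=\OG(m(t))$ if
\[
\sup|\partial^\alpha f(t)|\le m(t)\,C^{|\alpha|+1}|\alpha|!^{1/s}
\]
with $C$ independent of $t$ and $\alpha$. Constants $c,C$, and those implicit in $\lesssim$ and $\approx$, may depend on $U,F,I,K,M$. They never depend on $t$, on frequencies, or on the iteration index $n$. We always assume $t\ge T$, and we enlarge $T$ finitely many times. Standard facts on Gevrey functions are recalled in Appendix \ref{app}.

\section{Outline}\label{sec:outline}
After a reflection in $y$ we may assume that $U'>0$ on $I$. Fix closed intervals $I\Subset I_0\Subset I_*$ with $U'>0$ on $I_*$, and set
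\begin{equation}\label{param}
\theta=\frac1{100(2M+21)},\qquad s=1-\theta,\qquad\sigma=1-2\theta,\qquad\epsilon=\frac\theta6 .
\end{equation}

\medskip\noindent\textbf{Step 1: An approximate solution to all orders}\\
To leading order, particles move freely in the horizontal directions and their heights adjust to preserve volume. The density of particles per unit of horizontal speed is then inversely proportional to the vorticity, as in the kinetic form of the long wave equations \cite{Zak}. Starting from this picture, we prove the following in \S\ref{sec:approx}.

\begin{proposition}[Approximate solution]\label{prop:approx}
There is a smooth divergence-free field $u^E=Ue_1+V$ such that
\[
\partial_tu^E+u^E\cdot\nabla u^E+\nabla p^E=\cE,\qquad \cE^\sharp=\OG(e^{-ct^s}),
\]
the fields $V_{\ne}$ and $\cE_{\ne}$ are supported in $I_0$, and
\begin{equation}\label{Vbounds}
(V^1)^\sharp=\frac Ft+\OG(t^{-2}),\qquad
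(V^2)^\sharp=\frac F{U't^2}+\OG(t^{-3}),\qquad
(V^3)^\sharp=\OG(t^{-3}).
\end{equation}
\end{proposition}

Since $\bar F=0$, we have $\bar V^1=\OG(t^{-2})$ and $\bar V^2,\bar V^3=\OG(t^{-3})$. The field $\bar V$ contains the streamwise rolls driven by the wave. In general it is not supported in $I_0$.

\medskip\noindent\textbf{Step 2: Reduction of the error below every exponential}\\
The next proposition is proved in \S\ref{sec:corr}, using the estimates of \S\ref{sec:lin} and \S\ref{sec:norms}.

\begin{proposition}[Correction]\label{prop:corr}
There is a divergence-free field $w$ such that $u^A=u^E+w$ satisfies, for all $r$,
\[
\norm{w(t)}_{H^r}\le C_re^{-t^\sigma},\qquad
\norm{\PP(\partial_tu^A+u^A\cdot\nabla u^A)}_{H^r}\le C_re^{-ct^{1+\theta}} .
\]
\end{proposition}

We solve for $w$ backward in time. Requiring decay like $e^{-t^\sigma}$ limits the memory of the equation to times of order $t^{2\theta}$, so that lift-up and the Orr mechanism cost only a small power of $t$. The linearization about $u^E$ has exactly one additional term whose coefficient does not decay, namely $w^2\partial_yV^1e_1$. This term takes its input from $w^2$, and we show that it returns little to $w^2$, except at frequencies where $w$ is negligible.

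\medskip\noindent\textbf{Step 3: The exact solution}\\
We conclude by solving backward from large finite times, as in \cite{Mer}.

\begin{proposition}\label{prop:end}
Propositions \ref{prop:approx} and \ref{prop:corr} imply Theorem \ref{thm:main} and Corollary \ref{cor}.
\end{proposition}
\begin{proof}
We have $\norm{\nabla^ju^A}_{L^\infty}\le C_jt^{j-1}$ for $j\ge1$. Let $u_m$ be the smooth local solution of \eqref{euler} with $u_m(m)=u^A(m)$. Put $g=u_m-u^A$ and
\[
N_r(t)^2=\sum_{|\alpha|\le r}t^{-2|\alpha|}\norm{\partial^\alpha g}_{L^2}^2 .
\]
The powers of $t$ compensate for the growth of the derivatives of $u^A$. The usual energy estimate \cite[Chapter 3]{MB} therefore gives
\[
|N_r'|\le C_r(1+\norm{\nabla g}_{L^\infty})N_r+C_re^{-ct^{1+\theta}} .
\]
As long as $\norm{\nabla g}_{L^\infty}\le1$ on $[t,m]$, it follows that
\[
N_r(t)\le C_r\int_t^\infty e^{2C_r(t'-t)}e^{-ct'^{1+\theta}}dt'\le C_r'e^{-t}.
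\]
Since $\norm{\nabla g}_{L^\infty}\lesssim t^3N_3$, the case $r=3$ shows that $u_m$ extends to $[T,m]$ with $T$ independent of $m$. The bound then holds there for every $r$. A subsequence converges to a smooth solution $u$ with $\norm{u-u^A}_{H^r}\le C_rt^re^{-t}$. Composition with $\cT_t$ costs at most $C_rt^r$ in $H^r$, so \eqref{asym} follows from \eqref{Vbounds}.

For the corollary, note that $(\partial_yf)^\sharp=(\partial_y-tU'\partial_x)f^\sharp$. This gives (i) and the formula in (ii). Weak convergence follows from the Riemann--Lebesgue lemma, while $\norm{\omega+U'e_3}_{L^2}\to\norm{U'\partial_xF}_{L^2}>0$. Finally, suppose that $e\cdot\nabla u=0$ at one time, for a constant vector $e=(e^1,e^2,e^3)$. By uniqueness this holds at all times. Letting $t\to\infty$ gives $e^2U'=0$, so $e^2=0$. Then \eqref{asym} gives $e^1\partial_xF+e^3\partial_zF=0$, which proves (iii).
\end{proof}

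\section{Linearized Euler equations}\label{sec:lin}
For any vector field $w$, divergence-free or not, define
\begin{equation}\label{defL}
\cL w=(\partial_t+U\partial_x)w+U'w^2e_1-2\nabla\Delta^{-1}\partial_x(U'w^2).
\end{equation}
Then
\begin{equation}\label{divL}
\Div\cL w=(\partial_t+U\partial_x)\Div w,
\end{equation}
and on divergence-free fields $\cL$ is the linearized Euler operator. Let $S(t)$ be the group generated by $\cL w=0$. It preserves $(k,l)$. The second component of $\cL w=0$ involves only $w^2$, and applying $\Delta$ to it gives \eqref{rayleigh}. For $k=0$, $w^2$ is constant in time. The other components solve transport equations with sources bounded by $\norm{w^2}_{L^2}$. Thus \eqref{stable} implies
\begin{equation}\label{Sbound}
\norm{S(t)}_{L^2\to L^2}\lesssim\jap t^{M+1}.
\end{equation}
We first verify \eqref{stable} for our examples, using Arnold's quadratic form \cite{Arn}.

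\begin{lemma}\label{lem:arnold}
If $U''=-q(U-c)$ with $0\le q\le q_0<K^2$, then $U$ is stable of order $3$.
\end{lemma}
\begin{proof}
We may take $c=0$ and, by complex conjugation, $t\ge0$. Let $H=\kappa^2-\partial_y^2$. Equation \eqref{rayleigh} reads $\partial_tH\phi=-ikU(H\phi-q\phi)$. Hence $\phi=\phi_1+\phi_2$, where
\[
H\phi_1=e^{-iktU}H\phi(0),\qquad H\phi_2=qR,\qquad\partial_tR=-ikU(R-\phi),\quad R(0)=0.
\]
Multiplication by $e^{iktU}$ has norm $\lesssim\jap t^2$ with respect to $\norm{H\cdot}_{L^2}$. By duality, $\norm{\phi_1(t)}_{L^2}\lesssim\jap t^2\norm{\phi(0)}_{L^2}$. Also $\norm{\phi_2}_{L^2}\le\kappa^{-2}\sqrt{q_0}\norm{\sqrt qR}_{L^2}$. The real quantity $E=(qR,R-\phi_2)_{L^2}$ is therefore at least $(1-q_0/K^2)\norm{\sqrt qR}_{L^2}^2$, and
\[
E'=2\operatorname{Re}\,(q\partial_tR,R-\phi_2)_{L^2}=2\operatorname{Re}\,(ikUq\phi_1,R-\phi_2)_{L^2}\lesssim|k|\,\norm{\phi_1}_{L^2}\sqrt E .
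\]
So $\norm{\phi_2(t)}_{L^2}\lesssim\kappa^{-2}|k|\jap t^3\norm{\phi(0)}_{L^2}$.
\end{proof}

We now change the vertical variable. Choose a positive $\beta\in\cG^s(\T)$ with $\beta\ge|U'|$ everywhere and $\beta=U'$ near $I_*$. Define $v$ by $dv=\beta\,dy$, with the constant of integration chosen so that
\begin{equation}\label{defv}
U=v\ \text{ near }I_*,\qquad|\partial_vU|\le1\ \text{ everywhere},\qquad\partial_y=\beta\partial_v .
\end{equation}
Then $v$ ranges over a circle. Intervals in $y$ are identified with their images in $v$. In the rest of this section and in \S\S\ref{sec:norms}--\ref{sec:corr}, $\norm\cdot$ is the norm of $L^2(dx\,dv\,dz)$, and $(k,\xi,l)$ are the frequencies dual to $(x,v,z)$. We identify a Fourier multiplier with its symbol, and put $|D|=(\kappa^2+\xi^2)^{1/2}$.

For $0<\vartheta\le1$, call a real function $\varphi(\xi)$ \emph{$\vartheta$-slow} if it is bounded below and
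\[
|\varphi(\xi)-\varphi(\xi')|\le\min\big(\vartheta|\xi-\xi'|,\ 4|\xi-\xi'|^\sigma\big).
\]

\begin{lemma}\label{lem:slow}
Let $\varphi$ be $\vartheta$-slow, and fix $(k,l)$.
\begin{itemize}
\item[(i)] For a fixed $g=g(v)\in\cG^s$, the operator $e^\varphi ge^{-\varphi}-g$ has norm $O(\vartheta)$ on $L^2$. If also $|\varphi''|\lesssim\vartheta^2$, its norm is at most $\vartheta\norm{\partial_vg}_{L^\infty}+O(\vartheta^2)$.
\item[(ii)] If $\kappa\ge1$ and $\vartheta$ is small, then $\norm{e^\varphi|D|^{j+1}\Delta^{-1}f}\lesssim\norm{e^\varphi|D|^{j-1}f}$ for $j=0,1$.
\end{itemize}
\end{lemma}
\begin{proof}
The operator in (i) has matrix $(e^{\varphi(\xi)-\varphi(\xi')}-1)\hat g(\xi-\xi')$, and $|\hat g(\xi)|\lesssim e^{-c|\xi|^s}$ with $s>\sigma$. Young's inequality gives the first claim. For the second, the factor in parentheses is
\[
\varphi'(\xi)(\xi-\xi')+O\big(\vartheta^2|\xi-\xi'|^2e^{4|\xi-\xi'|^\sigma}\big),
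\]
and its first term contributes $-i\varphi'$ composed with multiplication by $\partial_vg$.

For (ii), Young's inequality also shows that multiplication by $\beta^{\pm1}$ is bounded for the norms $\norm{e^\varphi|D|^j\cdot}$, $|j|\le2$, uniformly in $\kappa\geq1$. The equation $\Delta\phi=f$ is
\[
\partial_v\beta\partial_v\phi-\kappa^2\beta^{-1}\phi=\beta^{-1}f .
\]
The operator $|D|^{-1}(\kappa^2\beta^{-1}-\partial_v\beta\partial_v)|D|^{-1}$ is uniformly bounded and positive definite. By (i), conjugation with $e^\varphi$ changes it by $O(\vartheta)$, so it remains invertible. This is the case $j=0$. The case $j=1$ follows by using the equation to estimate $\partial_v\beta\partial_v\phi$.
\end{proof}

The next lemma says that $S$ moves the frequency $\xi$ at a speed of essentially at most $|k|$. For fixed $(k,l)$, let $S_{\xi\xi'}(-\tau)$ be the $3\times3$ blocks of $S(-\tau)$ in the Fourier basis.

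\begin{lemma}\label{lem:speed}
There is $C_1$ such that, for $\tau\ge0$,
\[
|S_{\xi\xi'}(-\tau)|\le e^{-\epsilon|\xi-\xi'|^\sigma/6}\qquad\text{if}\quad|\xi-\xi'|\ge(1+\epsilon)|k|\tau+C_1\jap\tau^{1/\sigma}.
\]
\end{lemma}
\begin{proof}
Let $d=|\xi-\xi'|$ and $\vartheta=d^{\sigma-1}$. Fix a smooth function $g_0$ with $g_0(r)=r$ on $[-1,1]$, $|g_0'|\le1$, $|g_0|\le2$, and $g_0''$ bounded. Then $\varphi(\eta)=d^\sigma g_0((\eta-\xi')/(\xi-\xi'))$ is $\vartheta$-slow, $|\varphi''|\lesssim\vartheta^2$, and $\varphi(\xi)-\varphi(\xi')=d^\sigma$. Conjugate \eqref{defL} with $e^\varphi$. By Lemma \ref{lem:slow} and \eqref{defv}, the skew-adjoint term $ikU$ changes by at most $|k|(\vartheta+C\vartheta^2)$, and the last two terms remain bounded. Hence
\[
|S_{\xi\xi'}(-\tau)|\le\exp\big(-d^\sigma+\vartheta(1+C\vartheta)|k|\tau+C\tau\big).
\]
For large $C_1$, the second term is at most $(1-\epsilon/3)d^\sigma$ and the third is at most $\epsilon d^\sigma/6$.
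\end{proof}

\section{The approximate solution}\label{sec:approx}
In this section we prove Proposition \ref{prop:approx}. We work in the variables $(x,y,z)$.

By \eqref{Fhyp}, the map $(x,y,z)\mapsto(x-F,y,z)$ is a Gevrey diffeomorphism. Write its inverse as $\Psi_\infty=(x+\psi,y,z)$. Then $\psi=F\circ\Psi_\infty$ is supported in $I$, $1+\partial_x\psi>0$, and $\int\psi\,dx=\int F(1-\partial_xF)\,dx=0$.

We look for particle paths $X_t=\cT_t+\zeta(t)$ with the time-independent Jacobian $1+\partial_x\psi$. Let $\nabla_L=\nabla-tU'e_2\partial_x$, and let $\nabla_L\zeta$ be the matrix with entries $(\nabla_L)_j\zeta^i$. With $p$ the pressure as a function of the label, the Euler equations become
\begin{equation}\label{lagr}
\det(1+\nabla_L\zeta)=1+\partial_x\psi,\qquad(1+\nabla_L\zeta)^{\mathsf T}\partial_t^2\zeta+\nabla_Lp=0 .
\end{equation}

\subsection{Formal solution}
Put $h=1/t$, $\zeta=hZ$ and $p=h^4Q+h^3Q^0$, where $Z=\sum_{n\geq0}h^nZ_n$, $Q$ and $Q^0$ are formal power series and $Q^0$ does not depend on $x$. Define
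\[
\sD=h\nabla-U'e_2\partial_x,\qquad(NZ)_n=(n+1)(n+2)Z_n,\qquad G^j=\sD_jZ\cdot NZ .
\]
Then $\nabla_L\zeta=\sD Z$ and $\partial_t^2\zeta=h^3NZ$, and \eqref{lagr} reads
\begin{equation}\label{formal}
\det(1+\sD Z)=1+\partial_x\psi,\qquad NZ+G+\sD Q+\nabla Q^0=0 .
\end{equation}

\begin{lemma}\label{lem:formal}
The system \eqref{formal} has a formal solution whose coefficients are independent of $x$ for $y\notin I$ and satisfy
\[
Z_0=-\frac\psi{U'}e_2,\qquad\sup|\partial^\alpha(Z_n,Q_n,Q^0_n)|\le C^{n+|\alpha|+1}(n!\,|\alpha|!)^{1/s}.
\]
\end{lemma}
\begin{proof}
We use a norm of the type introduced by Boutet de Monvel and Kr\'ee \cite{BK}. Let $\cA$ be the space of series $g=\sum h^ng_n$ whose coefficients are independent of $x$ for $y\notin I$, and for which
\[
\norm g_\cA=\sum_{n,j\ge0}\frac{\delta^n\lambda^j}{(n+j)!^{1/s}}\max_{|\alpha|=j}\norm{\partial^\alpha g_n}_{H^2}<\infty .
\]
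Let $\cA^1=\{g\in\cA:\partial_xg\in\cA\}$. Extend $1/U'$ from $I$ to a function in $\cG^s(\T)$. Fix $\lambda>0$ so small that this function, $U'$ and $\psi$ lie in $\cA^1$. The parameter $\delta>0$ will be small. Leibniz' rule and the inequality $\binom{j_1+j_2}{j_1}\le\binom{n_1+n_2+j_1+j_2}{n_1+j_1}$ give, in both $\cA$ and $\cA^1$,
\begin{equation}\label{alg}
\norm{fg}+\norm{N^{-1}(f\,Ng)}\lesssim\norm f\norm g,\qquad
\norm{h\nabla g}+\norm{N^{-1}h\nabla Ng}\lesssim\delta\norm g,
\end{equation}
with constants independent of $\delta$. The versions with $N$ hold because $(n+1)(n+2)$ is increasing.

Series in $\cA$ with zero average in $x$ are supported in $I$. On them $U'\partial_x$ is invertible. By \eqref{alg} and a Neumann series, so is $\sD_2=h\partial_y-U'\partial_x$, and both $\sD_2^{-1}$ and $N^{-1}\sD_2^{-1}N$ are bounded from $\cA$ to $\cA^1$.

The derivations $\sD_j$ commute. With $\sM=\sD Z$, Piola's identity therefore gives
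\begin{equation}\label{piola}
\det(1+\sM)-1=\sD\cdot(Z+\cN),\qquad\cN=\tfrac12(\operatorname{tr}\sM-\sM)Z+\tfrac13(\operatorname{cof}\sM)^{\mathsf T}Z .
\end{equation}
For $Z\in\cA^1$ set
\[
R=\det(1+\sD Z)-1+U'\partial_xZ^2,\qquad Q=-\sD_2^{-1}(NZ^2+G^2)_{\ne},
\]
and consider the fixed point problem
\begin{subequations}\label{fixed}
\begin{align}
Z^2_{\ne}&=(U')^{-1}(-\psi+\partial_x^{-1}R_{\ne}),\label{fixa}\\
Z^j_{\ne}&=-N^{-1}(G^j+h\partial_jQ)_{\ne},\qquad j=1,3,\label{fixb}\\
\bar Z&=-(1-\PP)\bar\cN-\PP N^{-1}\bar G .\label{fixc}
\end{align}
\end{subequations}
The definition of $Q$, \eqref{fixa} and \eqref{fixb} give the part of \eqref{formal} with zero average in $x$. Equation \eqref{fixc} gives $\Div(\bar Z+\bar\cN)=0$, which by \eqref{piola} is the average of the first equation. It also gives $\PP(N\bar Z+\bar G)=0$, which is the average of the second equation with $Q^0=-\Delta^{-1}\Div(N\bar Z+\bar G)$.

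Write $O(\delta)$ for a map whose size and Lipschitz constant on bounded subsets of $\cA^1$ are $O(\delta)$. The matrix $\sM$ is the sum of $h\nabla Z$ and the rank one matrix $-U'\partial_xZ\otimes e_2$. So every term of $R$ and of $\operatorname{cof}\sM$ contains a factor $h\nabla Z$. The same is true of $G^1$ and $G^3$, and $N^{-1}Q$ is bounded in $\cA^1$. By \eqref{alg}, equations \eqref{fixa} and \eqref{fixb} have the form
\[
Z_{\ne}=-\frac\psi{U'}e_2+O(\delta)\qquad\text{in }\cA^1 .
\]
In \eqref{fixc}, the only terms without a factor $h\nabla Z$ are built from the averages of $U'Z^i\partial_xZ^j$ and $N^{-1}(U'\partial_xZ\cdot NZ)$. These depend only on $Z_{\ne}$. Thus
\[
\bar Z=\mathcal B(Z_{\ne},Z_{\ne})+O(\delta)
\]
with $\mathcal B$ bilinear and bounded uniformly in $\delta$. For small $\delta$, the right side of \eqref{fixed} preserves a product of two balls of fixed radii. It is a contraction there for the norm $\norm{Z_{\ne}}_{\cA^1}+\sqrt\delta\norm{\bar Z}_{\cA^1}$.

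At order $h^0$ we get $(Z_0)_{\ne}=-\psi e_2/U'$, and then $\bar Z_0=0$ because $\psi\partial_x\psi$ has zero average. The bounds on the coefficients follow from $(n+j)!\le2^{n+j}n!\,j!$.
\end{proof}

\subsection{Summation and return to Eulerian variables}
Fix an even $\chi\in\cG^s(\R)$ with $0\le\chi\le1$, $\chi=1$ on $[-1,1]$, and $\chi=0$ outside $(-2,2)$. For a large constant $L$, let $\gamma_0=1$, $\gamma_n(t)=1-\chi(t/(Ln^{1/s}))$, and
\[
\zeta=\sum_n\gamma_nt^{-n-1}Z_n,\qquad p=\sum_n\gamma_n\big(t^{-n-4}Q_n+t^{-n-3}Q^0_n\big).
\]
The sums are locally finite, and the functions $t^j\partial_t^j\gamma_n$ are bounded uniformly in $n$. On the support of $\gamma_n$ we have $C^nn!^{1/s}t^{-n}\le(Cn^{1/s}/t)^n\le e^{-n}$. Keeping one factor $Cn^{1/s}/t$ when $n\ge1$, we find
\begin{equation}\label{zeta}
\zeta=t^{-1}Z_0+\OG(t^{-2}),\qquad\partial_t\zeta=-t^{-2}Z_0+\OG(t^{-3}).
\end{equation}
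Insert $\zeta$ and $p$ in \eqref{lagr}, and group the terms by their order in \eqref{formal}. A term of order $n$ is a product of at most three coefficients, whose indices have a sum between $n-3$ and $n$. For $n<(t/2L)^s$ all the cutoffs involved equal one, and the terms of order $n$ cancel. The remaining terms of order $n$ add up to $\OG(n^Ce^{-n})$. Hence \eqref{lagr} holds up to errors $\OG(e^{-ct^s})$. The same bound holds for the first two time derivatives of the errors.

By \eqref{zeta} and Taylor's formula,
\[
\Psi_t:=\cT_{-t}\circ X_t=\big(x+\zeta^1-t[U(y+\zeta^2)-U(y)],\ y+\zeta^2,\ z+\zeta^3\big)=\Psi_\infty+\OG(t^{-1}).
\]
So $\Psi_t$ and $X_t$ are diffeomorphisms for large $t$, and $\Psi_t^{-1}$ satisfies uniform Gevrey bounds. Define $u^E=\partial_tX_t\circ X_t^{-1}$ and $p^E=p\circ X_t^{-1}$. Then $V=u^E-Ue_1$ satisfies
\[
V^\sharp\circ\Psi_t=[U(y)-U(y+\zeta^2)]e_1+\partial_t\zeta .
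\]
Together with \eqref{zeta} and $\psi=F\circ\Psi_\infty$, this gives \eqref{Vbounds}. Moreover
\[
\cE^\sharp\circ\Psi_t=\partial_t^2\zeta+(1+\nabla_L\zeta)^{-\mathsf T}\nabla_Lp,\qquad
(\Div u^E)^\sharp\circ\Psi_t=\partial_t\log\det(1+\nabla_L\zeta).
\]
Here $\nabla_L\zeta=\OG(1)$ and the determinant is bounded below. With $d=\Div u^E$, it follows that $\cE^\sharp$, $d^\sharp$ and $\partial_t(d^\sharp)$ are $\OG(e^{-ct^s})$.

For $y\notin I$ the map $X_t$ commutes with translations in $x$, and $\zeta^2=O(t^{-1})$. Thus $V_{\ne}$, $\cE_{\ne}$ and $d_{\ne}$ are supported in $I_0$. Finally, subtract $e_1\partial_x^{-1}d_{\ne}+\nabla\Delta^{-1}\bar d$ from $V$. This makes $V$ divergence-free and preserves the other properties, with a smaller $c$. Proposition \ref{prop:approx} is proved.

\section{Norms and preliminary estimates}\label{sec:norms}
\subsection{Definition of the weights}
For $r\ge0$ let $\Phi(r)=\Phi_t(r)=t^\theta(t+r)^{1-11\theta}$. This function is increasing in $t$ and $r$, and subadditive in $r$. Treating the cases $|r-r'|\le t$ and $|r-r'|\ge t$ separately, one finds
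\begin{equation}\label{modulus}
|\Phi(r)-\Phi(r')|\le\varpi(r-r'),\qquad\varpi(r):=\min\big(t^{-10\theta}|r|,\ |r|^{1-10\theta}\big).
\end{equation}
The two Fourier weights are
\[
A=e^{\Phi(\kappa)+\Phi(\rho)},\qquad B=e^{\Phi(\kappa)+\Phi(\rho_*)},\qquad
\rho=|\xi+kt|,\qquad\rho_*=\max\Big(\rho,\frac{|\xi-kt|}{1+\epsilon}\Big).
\]
Both are submultiplicative in $(k,\xi,l)$, and $A\le B$. The weight $A$ is compatible with multiplication by $V_{\ne}$. The weight $B$ is compatible with the group $S$. They differ only where $k\ne0$ and
\begin{equation}\label{sector}
-\frac{2+\epsilon}\epsilon<\frac\xi{kt}<-\frac\epsilon{2+\epsilon}.
\end{equation}
Fix $\pi_0\in\cG^s(\R)$ with $0\le\pi_0\le1$, compactly supported in $(-\infty,0)$ and equal to one on this interval. Let $\Pi=\pi_0(\xi/kt)$ for $k\ne0$, and $\Pi=0$ for $k=0$.

At the $n$-th step of the iteration we work on
\[
t\ge T_n:=\max(T,n^{1/(3\theta)}),\qquad J_n=\{v:\dist(v,I_0)\le d_0(1-1/n)\},
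\]
where $d_0>0$ is so small that all $J_n$ lie in $I_*$. The gap between $J_n$ and the complement of $J_{n+1}$ is $\delta_n=d_0/(n^2+n)\gtrsim t^{-6\theta}$. Let $\chi_n(v)$ be a Gevrey cutoff at scale $\delta_n$, with values in $[0,1]$, supported in $J_{n+1}$, and equal to one where $\dist(v,J_n)\le\delta_n/2$. The spatial weight is
\[
W=\exp\big(\Phi(\kappa)+(|k|t\dist(v,J_n))^\sigma\big).
\]
It acts by multiplication in the variables $(k,v,l)$. Throughout this section $t\ge T_n$.

\subsection{Products and the pressure}
\begin{lemma}\label{lem:prod}
\begin{itemize}
\item[(i)] Suppose that $f^\sharp=\OG(1)$ and that $f_{\ne}$ is supported in $I_*$. Then $\norm{A(fg)}\lesssim\norm{Ag}$ and $\norm{Af}\lesssim e^{2\Phi(0)}$. If $f=\bar f$, then also $\norm{B(fg)}\lesssim\norm{Bg}$ and $\norm{W(fg)}\lesssim\norm{Wg}$.
\item[(ii)] $\norm{A(\chi_ng)}\lesssim\norm{Ag}$.
\item[(iii)] The operators $\partial_i\partial_j\Delta^{-1}$ and $\PP$ are bounded for $\norm{A\cdot}$ and for $\norm{B\cdot}$.
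\end{itemize}
\end{lemma}
\begin{proof}
(i) Since $U=v$ on $I_*$, we have $|\hat f(k,\xi,l)|\lesssim e^{-c(\kappa+\rho)^s}$. The claims for $A$ and $B$ follow from \eqref{modulus} and Young's inequality. For $W$, write $f=\sum_lf_l(v)e^{ilz}$ with $\sup|f_l|\lesssim e^{-c|l|^s}$, and apply Young's inequality in $l$.

(ii) We have $|\hat\chi_n(\xi)|\lesssim|\xi|^{-1}\exp(-c(t^{-6\theta}|\xi|)^s)$. Treating $|\xi|\le t$ and $|\xi|\ge t$ separately gives $\varpi(\xi)\le t^{-3\theta}(t^{-6\theta}|\xi|)^s$. Hence
\[
\norm{A\chi_nA^{-1}-\chi_n}_{L^2\to L^2}\lesssim\sum_{\xi\ne0}t^{-10\theta}|\xi|e^{\varpi(\xi)}|\hat\chi_n(\xi)|\lesssim t^{-4\theta}.
\]

(iii) For fixed $(k,l)$, the functions $\log A$ and $\log B$ are $t^{-10\theta}$-slow. If $\kappa\ge1$ we apply Lemma \ref{lem:slow}(ii). If $\kappa=0$, the only nonzero operator is $\partial_y^2\Delta^{-1}$. It subtracts the mean, and both weights are smallest at $\xi=0$.
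\end{proof}

In the sector \eqref{sector} the pressure has a short range. This lets us pass from $A$ to $B$ away from $J_n$.

\begin{lemma}\label{lem:short}
There holds
\begin{subequations}
\begin{align}
\norm{W\Pi\PP w}&\lesssim\norm{Ww},\label{shorta}\\
\norm{Y\Pi\nabla\Delta^{-1}\partial_xf}&\lesssim t^{-1}\norm{Yf},\qquad Y\in\{A,W\},\label{shortb}\\
\norm{B(f-\chi_n\Pi f)}&\lesssim\norm{Af}+\norm{W\Pi f}.\label{shortc}
\end{align}
\end{subequations}
\end{lemma}
\begin{proof}
Fix $(k,l)$ with $k\ne0$, and let $\Lambda=|k|t$ and $d=\dist(v,v')$. Let $g(v)\in\cG^s$ be fixed. We claim that the kernel of $\Pi g\,\partial_i\partial_j\Delta^{-1}$ is bounded by
\begin{equation}\label{kernel}
C\Lambda e^{-c(\Lambda d)^s}.
\end{equation}
The kernel of $\Pi$ satisfies \eqref{kernel}, by Poisson summation. Up to a multiple of $g$, the operator $g\,\partial_i\partial_j\Delta^{-1}$ has a kernel
\[
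R(v,v')=\frac{g(v)}{\beta(v')}\sum_{m\in\Z}c_\pm\,\kappa\,e^{-\kappa|y-y'+2\pi m|},\qquad|c_\pm|\le1,
\]
where $c_\pm$ depends on the sign of $y-y'+2\pi m$. In particular $\int|R|\,dv\lesssim1$, which proves the claim when $\Lambda d\le1$.

Otherwise split $R(\cdot,v')$ with a Gevrey cutoff at scale $d$, equal to one within $d/4$ of $v'$ and supported within $d/2$ of $v'$. The near part is at distance at least $d/2$ from $v$, so it contributes \eqref{kernel}. For the far part use $\kappa^je^{-\kappa r/2}\le j!\,(2/r)^j$. By the chain rule, its $j$-th derivative in $v$ has $L^1$ norm at most $C^{j+1}j!^{1/s}d^{-j}$, uniformly in $\kappa$. Its Fourier coefficients are thus $O(e^{-c(d|\xi|)^s})$. The support of $\Pi$ contains $O(\Lambda)$ frequencies, all with $|\xi|\approx\Lambda$. This proves the claim.

Since $W(v)\le e^{(\Lambda d)^\sigma}W(v')$ and $\sigma<s$, Schur's test shows that kernels satisfying \eqref{kernel} are bounded for $\norm{W\cdot}$. This gives \eqref{shorta}. Next, $\Pi\partial_x=t^{-1}\Pi_1\beta^{-1}\partial_y$, where $\Pi_1$ is defined like $\Pi$ with $\pi_0(r)/r$ in place of $\pi_0(r)$. So \eqref{shortb} follows from the claim for $\Pi_1$ and from Lemma \ref{lem:prod}.

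For \eqref{shortc}, write $f-\chi_n\Pi f=(1-\Pi)f+f_1$ with $f_1=(1-\chi_n)\Pi f$. On the support of $1-\Pi$ we have $B=A$. At frequencies where $B\ne A$ we have $\rho_*\lesssim|k|t$. For such frequencies, and for $v$ in the support of $1-\chi_n$,
\[
\Phi(\rho_*)\le C|k|^{1-11\theta}t^{1-10\theta}\le c|k|^\sigma t^{1-8\theta}\le(|k|t\dist(v,J_n))^\sigma .
\]
Therefore $\norm{Bf_1}\le\norm{Af_1}+\norm{Wf_1}$, and we conclude by Lemma \ref{lem:prod}(ii).
\end{proof}

\subsection{Propagation of the weights}
For $t'>t$ let $\tau=t'-t$ and
\[
\mathsf K(t,t')=t'^{11\theta}\tau^{-1/2}\jap\tau^{M+4}e^{(t'^\sigma-t^\sigma)/2}.
\]
Observe that
\begin{equation}\label{memory}
t'^\sigma-t^\sigma\gtrsim\tau t^{-2\theta}\quad(\tau\le t),\qquad t'^\sigma-t^\sigma\gtrsim\tau^\sigma\quad(\tau\ge t).
\end{equation}
By \eqref{param}, $11\theta+2\theta(M+5)=1/100$. Hence, uniformly in $m\ge0$ and $n\ge1$,
\begin{equation}\label{integral}
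\int_t^\infty\mathsf K(t,t')\,t'^{-m}e^{-nt'^\sigma}dt'\lesssim t^{1/100}\,t^{-m}e^{-nt^\sigma}.
\end{equation}

\begin{lemma}\label{lem:prop}
\begin{itemize}
\item[(i)] If $f$ is supported in $I_*$, then $\norm{Y(t)(f\circ\cT_\tau)}\lesssim\norm{Y(t')f}$ for $Y\in\{A,W\}$.
\item[(ii)] For every vector field $w$, $\norm{B(t)S(-\tau)w}\lesssim\mathsf K(t,t')\norm{B(t')w}$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) On the $k$-th mode, composition with $\cT_\tau$ is multiplication by $e^{ik\tau U}$. The claim for $W$ follows because $W$ increases with $t$. For $A$, replace $e^{ik\tau U}$ by $\chi_*(v)e^{ik\tau v}$, where $\chi_*$ is a fixed Gevrey cutoff equal to one on $I_*$. The matrix of this operator is $O(e^{-c|\xi-\xi'-k\tau|^s})$. By \eqref{modulus}, $A(t,\xi)\le e^{\varpi(\xi-\xi'-k\tau)}A(t',\xi')$, and Schur's test applies.

(ii) Fix $(k,l)$; by symmetry take $k\ge0$. Write $\rho_*=\rho_*(t,\xi)$, $\rho_*'=\rho_*(t',\xi')$ and $E=C_1\jap\tau^{1/\sigma}$. We apply Schur's test to the matrix $B(t,\xi)S_{\xi\xi'}(-\tau)/B(t',\xi')$.

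If $|\xi-\xi'|\ge(1+\epsilon)k\tau+E$, then $\rho_*\le\rho_*'+2|\xi-\xi'|$. By \eqref{modulus} and Lemma \ref{lem:speed}, these entries contribute $O(1)$.

Suppose now that $|\xi-\xi'|\le k\tau+e$, where $e=\epsilon k\tau+E$. Then
\begin{equation}\label{branches}
kt+\xi\le\rho_*'+e,\qquad kt-\xi\le(1+\epsilon)\rho_*'+e .
\end{equation}
The quantity $-\xi-kt$ is bounded both by $\rho_*'+2k\tau+e$ and by $(1+\epsilon)\rho_*'-2kt+e$. Averaging these bounds with the weights $t/t'$ and $\tau/t'$ gives
\begin{equation}\label{branch3}
-\xi-kt\le(1+\epsilon\tau/t')\rho_*'+e .
\end{equation}
Also $2kt'=(kt'+\xi')+(kt'-\xi')\le(2+\epsilon)\rho_*'$, so $kt'\le2\rho_*'$. Put $a=3\epsilon\tau/t'=\theta\tau/(2t')$. From \eqref{branches} and \eqref{branch3} we get $\rho_*\le(1+a)\rho_*'+E$. Since $(t/t')^\theta\le1-2a$,
\[
\Phi_t(\rho_*)\le(1-2a)(1+a)\Phi_{t'}(\rho_*')+\varpi(E)\le\Phi_{t'}(\rho_*')-c\,\tau k^{1-11\theta}t'^{-10\theta}+\varpi(E).
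\]
We have $\varpi(E)\lesssim\jap\tau t^{-7\theta}$ for $\tau\le t$, and $\varpi(E)\lesssim\tau^{1-8\theta}$ for $\tau\ge t$. By \eqref{memory}, $\varpi(E)\le1+(t'^\sigma-t^\sigma)/2$.

Each row and column contains $O(k\tau+\jap\tau^2)$ entries of this second kind, and $|S_{\xi\xi'}|\lesssim\jap\tau^{M+1}$ by \eqref{Sbound}. It remains to note that
\[
\sup_{k\geq0}\ k\tau\,e^{-c\tau k^{1-11\theta}t'^{-10\theta}}\lesssim\tau\,(t'^{10\theta}/\tau)^{1/(1-11\theta)}\lesssim t'^{11\theta}(1+\tau^{-1/2}).\qedhere
\]
\end{proof}

\section{Correction of the approximate solution}\label{sec:corr}
We now prove Proposition \ref{prop:corr}. The second component of a vector field is given an extra weight:
\[
|w|_Y=\norm{Yw}+t^{1/8}\norm{Yw^2},\qquad Y\in\{A,B,W\}.
\]
In \S\ref{sec:shear} and \S\ref{sec:wave} we fix $n\ge1$, take $t\ge T_n$, and write $\mathsf h(t)=t^{-m}e^{-nt^\sigma}$ with $m\ge1$.

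\subsection{The forced problem near the shear flow}\label{sec:shear}
\begin{lemma}\label{lem:shear}
Let $G_1,G_2$ be divergence-free, with $|G_1|_A+|\Pi G_1|_W+|G_2|_B\le\mathsf h$. Then $\cL w=G_1+G_2$ has a divergence-free solution $w=a+b$, where $a$ is supported in $J_{n+1}$, the pair $(a,b)$ depends linearly on $(G_1,G_2)$, and
\[
|a|_A+|a|_W+|b|_B\lesssim t^{1/50}\,\mathsf h .
\]
\end{lemma}
\begin{proof}
First solve
\begin{equation}\label{eqa}
(\partial_t+U\partial_x)a+U'a^2e_1=\chi_n\Pi H,\qquad H=G_1+2\nabla\Delta^{-1}\partial_x(U'a^2),
\end{equation}
in the integral form
\[
a(t)=-\int_t^\infty(1+\tau U'e_1\otimes e_2)\,(\chi_n\Pi H)(t')\circ\cT_\tau\,dt'.
\]
The right side is supported in $J_{n+1}$, and its second component involves only $H^2$. By Lemmas \ref{lem:prod} and \ref{lem:prop}(i), its norm $|\cdot|_Y$ is at most $C\int_t^\infty\mathsf K(t,t')|\Pi H(t')|_Ydt'$ for $Y\in\{A,W\}$. By \eqref{shortb},
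\[
|\Pi H|_Y\le\mathsf h+Ct^{-1}|a|_Y .
\]
So \eqref{integral} gives a solution by contraction, with $|a|_A+|a|_W\lesssim t^{1/100}\mathsf h$. By Lemma \ref{lem:prod}(iii), $|H|_A+|\Pi H|_W\lesssim t^{1/100}\mathsf h$.

Next define
\[
b(t)=-\int_t^\infty S(-\tau)\,(G_2+H-\chi_n\Pi H)(t')\,dt'.
\]
By \eqref{shortc}, the source has norm $|\cdot|_B\lesssim t^{1/100}\mathsf h$. The second component of $S(-\tau)f$ involves only $f^2$. Lemma \ref{lem:prop}(ii) and \eqref{integral} therefore give $|b|_B\lesssim t^{1/50}\mathsf h$.

Equation \eqref{eqa} says that $\cL a=G_1-H+\chi_n\Pi H$, so $\cL(a+b)=G_1+G_2$. By \eqref{divL}, $\Div(a+b)$ is transported by the shear. It tends to zero in $L^2$ as $t\to\infty$, so it vanishes.
\end{proof}

\subsection{Interaction with the approximate solution}\label{sec:wave}
Since an error below every exponential is acceptable, we may discard very high frequencies. Define
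\[
P_1=\chi(\kappa/t^{9/8})\chi(\rho/t^{9/8}),\qquad P_2=\chi(\kappa/t^{9/8})\chi(\xi/t^{9/4}),
\]
\[
\cK_1w=V_{\ne}\cdot\nabla P_1w+P_1w\cdot\nabla V_{\ne},\qquad
\cK_2w=\bar V\cdot\nabla P_2w+P_2w\cdot\nabla\bar V,\qquad\cK=\cK_1+\cK_2 .
\]
On the support of $P_2$ we have $|k|t\le t^{9/4}$. For each $(k,l)$, the kernel of $\partial_v^jP_2$, $j=0,1$, is bounded by
\begin{equation}\label{P2kernel}
Ct^{9(j+1)/4}e^{-c(t^{9/4}\dist(v,v'))^s}.
\end{equation}
Thus $\norm{Y\partial_v^jP_2w}\lesssim t^{9j/4}\norm{Yw}$ for $Y=W$, and clearly also for $Y=A,B$. Recall that $\bar V^1=\OG(t^{-2})$ and $\bar V^2,\bar V^3=\OG(t^{-3})$. Lemma \ref{lem:prod}(i) now gives
\begin{equation}\label{K2}
\norm{Y\cK_2w}\lesssim t^{-3/4}\norm{Yw},\qquad Y\in\{A,B,W\}.
\end{equation}
The operator $\cK_1$ is not small for $\norm{A\cdot}$. The next lemma is the reason that $F$ need not be small.

\begin{lemma}\label{lem:wave}
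If $\Div w=0$, then $|\PP\cK_1w|_A+|\Pi\PP\cK_1w|_W\lesssim t^{-1/8}|w|_A$.
\end{lemma}
\begin{proof}
Let $\Gamma=\partial_v+t\partial_x$, whose symbol has modulus $\rho$. Then
\[
V_{\ne}\cdot\nabla=(V^1_{\ne}-t\beta V^2_{\ne})\partial_x+\beta V^2_{\ne}\Gamma+V^3_{\ne}\partial_z .
\]
Since $\beta=U'$ on $I_0$, the leading terms in \eqref{Vbounds} cancel in the first coefficient. After composition with $\cT_t$, all three coefficients are $\OG(t^{-2})$. In the same sense, all entries of $\nabla V_{\ne}$ are $\OG(t^{-1})$ except for $\partial_yV^1_{\ne}$, which is $\OG(1)$. Put
\[
f=V^1_{\ne},\qquad g=(P_1w^2)\,\partial_yf .
\]
By Lemma \ref{lem:prod}(i),
\begin{equation}\label{g1}
\norm{A(\cK_1w-ge_1)}\lesssim t^{-7/8}\norm{Aw},\qquad\norm{Ag}\lesssim\norm{Aw^2},\qquad\norm{A\Gamma g}\lesssim t^{9/8}\norm{Aw^2}.
\end{equation}
In the last bound we used that $(\Gamma\partial_yf)^\sharp=\partial_v(\partial_yf)^\sharp$.

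We need one more estimate on $g$. Let $\nabla_h=(\partial_x,\partial_z)$ and $q=P_1(\beta^{-1}w^1,\beta^{-1}w^3)$. Since $\Div w=0$, we have $\partial_vP_1w^2=-\nabla_h\cdot q$. Hence
\[
g=\partial_y(fP_1w^2)+\nabla_h\cdot(\beta fq)-\beta q\cdot\nabla_hf .
\]
Both $f^\sharp$ and $\nabla_hf^\sharp$ are $\OG(t^{-1})$, so
\begin{equation}\label{g2}
\norm{A|D|^{-1}g_{\ne}}\lesssim t^{-1}\norm{Aw}.
\end{equation}

For $k\ne0$ there holds
\begin{equation}\label{symbol}
\frac{|k|}{|D|}\le t^{-1/8}+\frac{t^{1/2}}{|D|}+2t^{-11/8}\rho .
\end{equation}
Indeed, the left side is at most one, so \eqref{symbol} is clear unless $t^{1/2}<|D|<t^{1/8}|k|$. In that case $|k|>t^{3/8}$ and $\rho\ge|k|t/2\ge t^{11/8}/2$. The second component of $\PP(ge_1)$ is $-\partial_y\Delta^{-1}\partial_xg$. By Lemma \ref{lem:slow}(ii) and \eqref{g1}--\eqref{symbol},
\[
\norm{A\partial_y\Delta^{-1}\partial_xg}\lesssim\norm{A|D|^{-1}\partial_xg}\lesssim t^{-1/8}\norm{Aw^2}+t^{-1/2}\norm{Aw}\lesssim t^{-1/4}|w|_A .
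\]
With \eqref{g1} and Lemma \ref{lem:prod}(iii), this proves the bound on $|\PP\cK_1w|_A$.

Finally, $\cK_1w$ is supported in $I_0\subset J_n$. Thus $\norm{W\cK_1w}\le e^{-\Phi(0)}\norm{A\cK_1w}$, and the bound on $|\Pi\PP\cK_1w|_W$ follows from \eqref{shorta}.
\end{proof}

\begin{proposition}\label{prop:linear}
Let $G_1,G_2$ be divergence-free, with
\[
\norm{AG_1}+\norm{W\Pi G_1}+\norm{BG_2}\le t^{-7}e^{-nt^\sigma}\qquad(t\ge T_n).
\]
Then $\cL w+\PP\cK w=G_1+G_2$ has a divergence-free solution $w=a+b$ on $[T_n,\infty)$, with $a$ supported in $J_{n+1}$ and
\begin{equation}\label{wn}
\norm{Aa}+\norm{Bb}\le t^{-6}e^{-nt^\sigma}.
\end{equation}
\end{proposition}
\begin{proof}
Consider pairs $(a,b)$ with $a$ supported in $J_{n+1}$ and $\Div(a+b)=0$, with the norm
\[
\sup_{t\ge T_n}t^6e^{nt^\sigma}\big(|a|_A+|a|_W+|b|_B\big).
\]
Send such a pair to the solution given by Lemma \ref{lem:shear} for the sources
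\[
G_1-\PP\cK_1(a+b)-\PP\cK_2a,\qquad G_2-\PP\cK_2b .
\]
Note that $|a+b|_A\le|a|_A+|b|_B$. By Lemma \ref{lem:wave}, \eqref{K2}, Lemma \ref{lem:prod}(iii) and \eqref{shorta}, the linear part of this affine map has norm $O(T^{1/50-1/8})$. Its constant part has norm $O(T^{1/50+1/8-1})$. Both are at most $1/2$ for large $T$, uniformly in $n$. The fixed point is the required solution.
\end{proof}

\subsection{The nonlinear term}
Define $\cQ(w,w')=\PP P_2\Div(w\otimes w')$.

\begin{lemma}\label{lem:nonlin}
Let $w=a+b$ and $w'=a'+b'$, with $a,a'$ supported in $J_n$, and let $t\geq T_n$. Put $G_2=\cQ(b,b')$ and $G_1=\cQ(w,w')-G_2$. Then
\[
\norm{AG_1}+\norm{W\Pi G_1}+\norm{BG_2}\lesssim t^{9/2}\big(\norm{Aa}+\norm{Bb}\big)\big(\norm{Aa'}+\norm{Bb'}\big).
\]
\end{lemma}
\begin{proof}
By Lemma \ref{lem:prod}(iii) and \eqref{shorta} we may omit $\PP$ and $\Pi$. Write $\partial_yf=\partial_v(\beta f)-(\partial_v\beta)f$, and absorb the coefficients into one of the factors. It is then enough to estimate $P_2\partial(ff')$, where $\partial\in\{1,\partial_x,\partial_v,\partial_z\}$.

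For $Y\in\{A,B\}$, submultiplicativity and the Cauchy--Schwarz inequality give
\begin{equation}\label{supprod}
\sup_{k,\xi,l}Y|\widehat{ff'}|\lesssim\norm{Yf}\norm{Yf'}.
\end{equation}
The support of $P_2$ contains $O(t^{9/2})$ frequencies, and $|D|\lesssim t^{9/4}$ there. This proves the bounds for $A$ and $B$.

Each product in $G_1$ is supported in $J_n$. For each $(k,l)$, the corresponding mode of $e^{\Phi(\kappa)}(ff')$ has norm $\lesssim\norm{Af}\norm{Af'}$ in $L^1_v$. By \eqref{P2kernel}, the same mode of $WP_2\partial(ff')$ has norm $\lesssim t^{27/8}\norm{Af}\norm{Af'}$ in $L^2_v$. Summing the squares over the $O(t^{9/4})$ modes gives the bound for $W$.
\end{proof}

Each use of Proposition \ref{prop:linear} enlarges the support of $a$, so we use a series rather than a fixed point argument. Define $w_n=a_n+b_n$ on $[T_n,\infty)$ by
\begin{equation}\label{series}
(\cL+\PP\cK)w_1=-\PP\cE,\qquad(\cL+\PP\cK)w_n=-\sum_{i+j=n}\cQ(w_i,w_j)\quad(n\ge2).
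\end{equation}
We claim that this is possible with $a_n$ supported in $J_{n+1}$ and $(a_n,b_n)$ satisfying \eqref{wn}.

For $n=1$ take $G_1=-\PP\cE_{\ne}$ and $G_2=-\PP\bar\cE$. By Lemma \ref{lem:prod}(i), $\norm{A\cE}\lesssim e^{2\Phi(0)-ct^s}$. Moreover $\cE_{\ne}$ is supported in $J_1=I_0$, and $B=A$ for $k=0$. Since $s>\sigma>1-10\theta$, Proposition \ref{prop:linear} applies.

For $n\ge2$, the fields $a_1,\dots,a_{n-1}$ are supported in $J_n$. By Lemma \ref{lem:nonlin} and $n\le t^{3\theta}$, the source in \eqref{series} has norm at most
\[
Cn\,t^{9/2-12}e^{-nt^\sigma}\le t^{-7}e^{-nt^\sigma}.
\]
Proposition \ref{prop:linear} applies again, and the claim follows by induction.

\subsection{Proof of Proposition \ref{prop:corr}}
Let $\nu_n(t)=1-\chi(t/T_n)$, and for $t\ge2T$ set $w=\sum_n\nu_nw_n$. Only indices $n\le t^{3\theta}$ contribute, and $\norm{Aw}\lesssim e^{-t^\sigma}$. Since $\log A\ge(t+\kappa+\rho)^{1-11\theta}$ and $|D|\lesssim(t+\kappa+\rho)^2$, we have
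\begin{equation}\label{sobolev}
(t+|D|)^r\le C_rA^{1/2}\qquad\text{for all }r .
\end{equation}
This proves the bound on $w$.

By \eqref{series},
\[
(\cL+\PP\cK)w+\cQ(w,w)+\PP\cE=\sum_n\nu_n'w_n+\sum_{i,j}(\nu_i\nu_j-\nu_{i+j})\cQ(w_i,w_j).
\]
If $n\le(t/2)^{3\theta}$, then $\nu_n=1$ and $\nu_n'=0$. So every nonzero term on the right has $n$ or $i+j$ larger than $(t/2)^{3\theta}$. Since $3\theta+\sigma=1+\theta$, the bound \eqref{wn} and Lemma \ref{lem:nonlin} show that the right side has norm $\norm{A\cdot}\lesssim e^{-ct^{1+\theta}}$.

The left side differs from $\PP(\partial_tu^A+u^A\cdot\nabla u^A)$ only through the cutoffs $P_1$ and $P_2$. On the support of $1-P_1$ or $1-P_2$ we have $\kappa+\rho\ge t^{9/8}$, and hence $A\ge e^{t^{11/10}}$. By \eqref{sobolev} and \eqref{supprod}, the fields $(1-P_i)w$ and $(1-P_2)\Div(w\otimes w)$ are $O(e^{-t^{11/10}/2})$ in every $H^r$. The derivatives of $V$ grow at most polynomially in $t$. The difference is therefore $O(e^{-ct^{1+\theta}})$ in every $H^r$.

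After replacing $T$ by $2T$, this proves Proposition \ref{prop:corr}, and with it Theorem \ref{thm:main}.

\section{Extension to the Couette flow}\label{sec:couette}
We give the changes needed for Theorem \ref{thm:couette}. Now $y\in\R$, $v=y$, $\beta=1$, and $I$ is any interval containing the support of $F$. By \eqref{kelvin}, the bound \eqref{stable} holds with $M=2$, and we use the corresponding parameters \eqref{param}.

In \S\ref{sec:approx}, the space $\cA$ is built on $H^2(\T\times\R\times\T)$, and $U'=1$ acts as a constant. Only the gradient of $Q^0$ is needed, and it is given by $\nabla Q^0=-(N\bar Z+\bar G)$. The bounds $\OG$ on $V$ and $\cE$ now hold for the derivatives in $L^2$ as well as in $L^\infty$, since composition with $\Psi_t^{-1}$ preserves both. In the last step we subtract $e_1\partial_x^{-1}d_{\ne}+(1-\PP)\bar V$ from $V$.

To see that this correction is still $\OG(e^{-ct^s})$, only the average $V^2_{00}$ of $V^2$ over $x$ and $z$ needs attention. Let $r$ be the error in the first equation of \eqref{lagr}. By \eqref{piola}, its average over $x$ and $z$ is $\partial_yr_1$, where $r_1$ is the truncation error in the average of $h(Z^2+\cN^2)$. By \eqref{fixc} this average vanishes as a formal series, so $r_1$ and its time derivatives are $\OG(e^{-ct^s})$. Now $V^2_{00}(t,Y)$ is, up to a constant factor, the integral of $\partial_tr$ over the set of labels $\{y+\zeta^2<Y\}$. The integral over $\{y<Y\}$ is a multiple of $\partial_tr_1(t,Y)$. The remainder is an integral of $\partial_tr$ between $Y$ and a uniformly Gevrey graph at distance $O(t^{-1})$ from $Y$. Both terms, and their time derivatives, are $\OG(e^{-ct^s})$.

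In \S\S\ref{sec:norms}--\ref{sec:corr}, sums over $\xi$ become integrals, and $\PP$ is a bounded Fourier multiplier. The group $S$ preserves $\xi+kt$, so
\[
\norm{A(t)S(-\tau)w}\lesssim\jap\tau^3\norm{A(t')w}\lesssim\mathsf K(t,t')\norm{A(t')w}.
\]
We may thus take $B=A$ and $a=0$, and count every source as $G_2$. The weight $W$ and the cutoffs $\Pi$ and $\chi_n$ are not needed. The estimates for $A$ in Lemma \ref{lem:prod}(i), \eqref{K2}, Lemma \ref{lem:wave} and Lemma \ref{lem:nonlin} are unchanged, and Proposition \ref{prop:corr} follows as before. The proof of Proposition \ref{prop:end} uses only derivatives of $u^A$, so it applies to solutions with $u-ye_1\in H^r$.

\appendix
\section{Gevrey functions}\label{app}
We use the following standard facts for $0<s<1$; see \cite{Rod} and, for inverse maps, \cite{Kom}.

\begin{itemize}
\item[(a)] The bound $\OG(1)$ is preserved by differentiation, products and composition. It is preserved by taking the reciprocal of a function bounded away from zero, and the inverse of a diffeomorphism whose Jacobian is bounded away from zero. The new constants depend only on the old ones and on these lower bounds.
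\item[(b)] There are nonnegative compactly supported functions in $\cG^s(\R)$ with integral one. Convolving the indicator function of an interval with a rescaled copy gives a \emph{Gevrey cutoff at scale $d$}. Its derivatives satisfy $|\partial^j\chi|\le C^{j+1}j!^{1/s}d^{-j}$, and for $j\ge1$ they are supported on a set of measure $O(d)$.
\item[(c)] If $\norm{\partial^jf}_{L^1}\le C^{j+1}j!^{1/s}d^{-j}$ for all $j\ge0$, on $\R$ or on a circle, then $|\hat f(\xi)|\le C'e^{-c(d|\xi|)^s}$, where $c$ and $C'$ depend only on $C$ and $s$. This follows by integrating by parts $j\approx(d|\xi|)^s$ times.
\end{itemize}

\end{document}
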